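\documentclass[12pt,leqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{IntroMain}{Theorem \ref{main}}
\newtheorem*{IntroGel}{Corollary \ref{gelander}}
\newtheorem*{IntroEven}{Theorem \ref{even}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{remark}[theorem]{Remark}

\newcommand\Z{\mathbb{Z}}
\newcommand\vol{\operatorname{vol}}
\newcommand\Int{\operatorname{int}}
\newcommand\calp{\mathcal{P}}
\newcommand\cals{\mathcal{S}}

\newcommand\MainText{For $n\geq4$ and $0<a\leq1$ there are constants $\Delta$ and $C$ such that every complete, finite-volume Riemannian $n$-manifold $M$ with sectional curvatures in $[-1,-a^2]$ is homotopy equivalent to a $(\Delta,C\vol M)$-complex.}
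\newcommand\GelText{Let $G$ be a connected, center-free semisimple Lie group without compact factors, with symmetric space $X$. There are constants $\Delta$ and $C$ such that for every torsion-free irreducible lattice $\Gamma<G$, assumed arithmetic if $\dim X=3$, the manifold $M=X/\Gamma$ is homotopy equivalent to a $(\Delta,C\vol M)$-complex.}
\newcommand\EvenText{For each even $n$ there are constants $\Delta$ and $C$ such that every closed hyperbolic $n$-manifold $M$ has a triangulation by geodesic simplices that is a $(\Delta,C\vol M)$-complex. If $M$ is complete and non-compact, of finite volume, the same holds for the complement of a disjoint union of convex cusp neighborhoods.}

\begin{document}

\title{Volume and simplicial complexity of hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A finite-volume manifold of dimension at least four with pinched negative curvature is shown to be homotopy equivalent to a simplicial complex of bounded degree whose size is linear in the volume. No bound on the injectivity radius is assumed. This proves the non-arithmetic cases of Gelander's homotopy complexity conjecture, and hence, with work of Fr\k{a}czyk--Hurtado--Raimbault, the whole conjecture. Even-dimensional hyperbolic manifolds are shown to have geodesic triangulations with the same bounds.
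\end{abstract}

\maketitle

This paper bounds the number of simplices needed to describe a hyperbolic manifold by a constant multiple of its volume. Every non-empty finite subset of a finite-volume hyperbolic manifold is the vertex set of a canonical polyhedral decomposition, its Delaunay tessellation \cite{DeB}. If the subset is a fine net, the number of cells in the thick part is at most proportional to the volume. In dimension three nothing similar holds for the thin part, since Dehn filling produces infinitely many homotopy types of bounded volume \cite{Th}. We show that this is special to dimension three.

The \emph{degree} of a vertex is the number of edges containing it. A \emph{$(\Delta,v)$-complex} is a simplicial complex with at most $v$ vertices, each of degree at most $\Delta$.

\begin{IntroMain}\MainText\end{IntroMain}

Gelander conjectured such a bound for all irreducible finite-volume locally symmetric manifolds of non-compact type, other than the non-arithmetic ones of dimension three \cite[Conj.~1.3]{Gel}. He proved it for non-compact arithmetic manifolds. Fr\k{a}czyk \cite{Fr} proved it for arithmetic hyperbolic $3$-manifolds, and Fr\k{a}czyk--Hurtado--Raimbault \cite{FHR} for all arithmetic manifolds. These arguments use arithmetic to control the thin part. They do not apply to non-arithmetic hyperbolic manifolds, which can have arbitrarily short closed geodesics in every dimension \cite{BT}. Theorem \ref{main} supplies the remaining cases.

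\begin{IntroGel}\GelText\end{IntroGel}

The closest earlier result that we know is due to Bader--Gelander--Sauer \cite{BaGS}. For curvatures in $[-1,0)$ they find a complex with the bounds above that models a thick part of $M$ together with its boundary. For $n\neq3$ they deduce a linear bound on the logarithm of the torsion in homology, complementing Gromov's bound on Betti numbers \cite{BGS}. To recover $M$ from such a model one must still fill in the tubes around short geodesics. Each tube is homotopy equivalent to a circle, but a short loop on its boundary may wind around the core an enormous number of times, so the attaching map has no evident simplicial model of linear size.

Our filling proceeds through a sequence of nested convex layers. If the boundary of a tube has $m$ vertices then its $i$th layer is covered by about $2^{-i}m$ unit balls. These balls are not embedded: the number of deck transformations that nearly preserve one is exponential in $i$. But the exponents of these transformations form a set of integers with small doubling. Its additive relations define a free abelian group of bounded rank, and a dyadic construction gives classifying spaces for these groups, compatible with the maps between them, of size polynomial in $i$. The total cost is therefore $m\sum_i2^{-i}(i+1)^C$.

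For hyperbolic manifolds of even dimension a different argument gives more.

\begin{IntroEven}\EvenText\end{IntroEven}

Away from the tubes this triangulation subdivides a Delaunay tessellation. We do not know whether Theorem \ref{even} holds in odd dimensions $n\geq5$, even for triangulations that are not geodesic.

Section \ref{thick} sets up a thick--thin decomposition with convex thin pieces, and Section \ref{layers} describes the layers of a tube. Sections \ref{abelian} and \ref{degree} are combinatorial. We prove Theorem \ref{main} in Section \ref{filling}. Section \ref{triangulating}, which depends only on Section \ref{thick}, proves Theorem \ref{even}.

\section{A convex thick--thin decomposition}\label{thick}

Throughout, $M=X/\Gamma$ is a complete finite-volume manifold of dimension $n\geq2$ with curvatures in $[-1,-a^2]$, and $X$ is its universal cover. A quantity is \emph{bounded} if it has a bound depending only on $n$ and $a$. Except in Sections \ref{abelian} and \ref{degree}, $C$ denotes such a bound, which may change from line to line. We write $B_t(A)$ for the closed $t$-neighborhood of $A$, and call a set \emph{$r$-separated} if its points are pairwise at distance at least $r$.

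The first two facts below follow from standard comparison theorems. The third is the Margulis lemma; see \cite{BGS} or \cite[\S3]{Bow}.

\begin{fact}\label{packing}
A ball of radius $t$ in $X$ is covered by $\beta(t,r)$ sets of diameter at most $r$, where $\beta$ depends only on $n$, $t$ and $r$. In particular, an $r$-separated subset of any quotient of $X$ has at most $\beta(t,r/2)$ points in a ball of radius $t$.
\end{fact}

\begin{fact}\label{contract}
Nearest-point projection to a closed convex set $\Omega\subset X$ is $1$-Lipschitz. There is a bounded $t_0\geq10$ such that if $x$ and $y$ are at distance at least $t_0$ from $\Omega$ and $d(x,y)\leq2$, then their projections are at distance at most $d(x,y)/2$.
\end{fact}

\begin{fact}\label{margulis}
Each non-trivial element of $\Gamma$ lies in a unique maximal elementary subgroup $P$. Such a subgroup is its own normalizer. Either it is \emph{axial}, that is, infinite cyclic and acting by translation on a geodesic, its axis; or it is \emph{parabolic}, and preserves each horosphere centered at some point at infinity. There exists $\epsilon=\epsilon(n)\in(0,1/10)$ such that for each $x\in X$, the elements moving $x$ by at most $\epsilon$ lie in one such subgroup.
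\end{fact}

We measure thinness by counting. For a maximal elementary subgroup $P$ let
$$\nu_P(x)=\#\{\gamma\in P\mid d(x,\gamma x)\leq\epsilon\}.$$
By Fact \ref{margulis} the sets $\{\nu_P\geq2\}$ are pairwise disjoint.

\begin{lemma}\label{harnack}
At most $\beta(t,\epsilon)\nu_P(x)$ elements of $P$ move $x$ by at most $t$. If $d(x,y)\leq t$ then $\nu_P(y)\leq\beta(2t+\epsilon,\epsilon)\nu_P(x)$.
\end{lemma}

\begin{proof}
Cover $B_t(x)$ as in Fact \ref{packing}. If $\gamma x$ and $\gamma'x$ lie in the same set then $\gamma^{-1}\gamma'$ is counted by $\nu_P(x)$. This proves the first assertion. The second follows, since an element counted by $\nu_P(y)$ moves $x$ by at most $2t+\epsilon$.
\end{proof}

Displacement functions are convex, so $\nu_P$ does not decrease as a point moves directly toward the axis or the fixed point of $P$. It is constant on the axis, if there is one. Since triangles in $X$ are thin, each superlevel set $T$ of $\nu_P$ is therefore quasiconvex with a bounded constant. By a theorem of Anderson, in the form \cite[Prop.~2.5.4]{Bow}, the closed convex hull of a $\lambda$-quasiconvex set lies within a distance of it that depends only on $\lambda$ and the pinching. So there is a bounded $t_1$ such that the closed convex hull of $T$ lies in $B_{t_1}(T)$.

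\begin{definition}\label{omega}
Let $Q=2\beta(2(t_0+t_1+1)+\epsilon,\epsilon)$ and $\delta=\epsilon/(10Q)$. For $i\geq0$ let $T_i(P)=\{\nu_P\geq Q^{i+1}\}$, let $H_i(P)$ be its closed convex hull, and let $\Omega_i(P)=B_1(H_i(P))$. Say $P$ is \emph{deep} if $T_0(P)\neq\emptyset$.
\end{definition}

The sets $\Omega_i(P)$ are convex and $P$-invariant.

\begin{lemma}\label{nested}
The following hold.
\begin{enumerate}
\item $B_{t_0}(\Omega_0(P))\subset\{\nu_P\geq2\}$, so these neighborhoods are pairwise disjoint.
\item $B_{t_0}(\Omega_{i+1}(P))\subset T_i(P)\subset\Int\Omega_i(P)$.
\item If $x$ lies in no $T_0(P)$ then each non-trivial element of $\Gamma$ moves $x$ by more than $10\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
A point of $B_{t_0}(\Omega_i(P))$ is within $t_0+t_1+1$ of $T_i(P)$, so $\nu_P\geq2Q^i$ there by Lemma \ref{harnack}. This gives (1) and (2). If $\gamma\in P-\{1\}$ moves $x$ by at most $\epsilon/Q$ then $1,\gamma,\dots,\gamma^Q$ are all counted by $\nu_P(x)$. This gives (3).
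\end{proof}

For deep $P$ the quotient $\Int\Omega_0(P)/P$ embeds in $M$. We call it a \emph{tube} if $P$ is axial and a \emph{cusp} if $P$ is parabolic.

\begin{lemma}\label{cusp}
Let $P$ be parabolic, and let $R$ be a closed, convex, $P$-invariant set with $\Omega_0(P)\subset R\subset\{\nu_P\geq2\}$. Then $R/P$ is homeomorphic to $(\partial R/P)\times[0,\infty)$.
\end{lemma}

\begin{proof}
Consider a geodesic with one end at the fixed point of $P$. The displacement of each non-trivial element of $P$ tends to $0$ toward that end, so by convexity it increases to infinity toward the other. Since $P$ is infinite and discrete, the geodesic lies in $T_0(P)\subset\Int R$ near the first end and outside $R$ near the second. By convexity it meets $\partial R$ in a single point, which depends continuously on the geodesic.
\end{proof}

Let $M_0$ be the complement in $M$ of the tubes and cusps, and let $\cals$ be a maximal $\delta/2$-separated subset of $M_0$. By Lemma \ref{nested}(3), $|\cals|\leq C\vol M$. Let $O$ be the union of the open $\delta$-balls centered in $\cals$, and let $N$ be their nerve. It has bounded degree. For a tube $W=\Int\Omega_0(P)/P$, let $L_W\subset N$ consist of the simplices whose balls have a common point in $W$. The $L_W$ are non-empty and pairwise disjoint. The lifts to $X$ of these balls, intersected with $\Int\Omega_0(P)$, have a nerve $\widetilde L_W$ on which $P$ acts freely with quotient $L_W$.

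\begin{definition}
A \emph{filling} of $W$ is a simplicial complex $K_W$ containing $L_W$, or a subdivision of it, with a homotopy equivalence $K_W\to K(P,1)$ whose restriction classifies the cover $\widetilde L_W\to L_W$.
\end{definition}

\begin{proposition}\label{pushout}
If $K_W$ is a filling for each tube $W$, then the space obtained by attaching each $K_W$ to $N$ along $L_W$ is homotopy equivalent to $M$.
\end{proposition}

\begin{proof}
By Lemma \ref{cusp}, $M$ deformation retracts to the complement of its cusps. We claim that the union $M'$ of $O$ with the tubes does too.

Let $P$ be parabolic and let $x\in\Int\Omega_0(P)$ project into $O$. Let $y$ be the nearest point of $H_0(P)$ to $x$, so $1-\delta<d(x,y)<1$. Push $x$ directly away from $y$ until it reaches $\partial\Omega_0(P)$. We must check that it stays over $O$. This holds on the last $\delta/2$ of the path by maximality of $\cals$. Suppose that $z$ is on the path, with $d(z,y)\leq1-\delta/2$, and that $d(z,s)<\delta$ for a lift $s$ of a point of $\cals$. If the angle at $z$ between $s$ and $y$ were at most $\pi/2$ then Toponogov's theorem would give
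$$\cosh d(s,y)\leq\cosh\delta\,\cosh(1-\delta/2)<\cosh1,$$
although $s\notin\Int\Omega_0(P)$. So the angle is obtuse, and the distance to $s$ decreases as $z$ moves on. This proves the claim.

Now $M'$ is the homotopy pushout of $O\leftarrow\bigsqcup(O\cap W)\to\bigsqcup W$. Non-empty intersections of our balls, with each other and with any $W$, lift homeomorphically to convex sets. By the nerve lemma a partition of unity therefore gives a homotopy equivalence $O\to N$ that restricts to homotopy equivalences $O\cap W\to L_W$, and these lift to the $P$-covers. Each $W$ is a $K(P,1)$, and a map to a $K(P,1)$ is determined up to homotopy by the $P$-cover that it induces. So our diagram has the same homotopy pushout as $N\leftarrow\bigsqcup L_W\to\bigsqcup K_W$.
\end{proof}

\section{The layers of a tube}\label{layers}

Assume $n\geq4$ and fix a tube $W$, with group $P=\langle g\rangle$. We drop $P$ and $W$ from the notation. Let $V$ and $\widetilde V\subset X$ be the vertex sets of $L$ and $\widetilde L$, and let $m=|V|$. The translation length $\ell$ of $g$ is at most $\epsilon$. Since $\nu\leq1+2\epsilon/\ell$ there is a largest $k$ with $T_k\neq\emptyset$. We redefine $\Omega_{k+1}$ to be the axis.

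Let $f_0\colon\widetilde V\to X$ be the inclusion. For $1\leq i\leq k+1$ let $f_i$ be $f_{i-1}$ followed by projection to $\Omega_i$. Define $P$-invariant pseudometrics on $\widetilde V$ by
$$\rho_i(p,q)=d(f_i(p),f_i(q)),$$
and let $\bar\rho_i$ be the quotient pseudometrics on $V$.

\begin{lemma}\label{metrics}
The following hold, and (1) also holds for the $\bar\rho_i$.
\begin{enumerate}
\item For $i\leq k$, $\rho_{i+1}\leq\rho_i\leq\rho_{i+1}+C$. If $i<k$ and $\rho_i(p,q)\leq2$ then $\rho_{i+1}(p,q)\leq\rho_i(p,q)/2$.
\item For $i\leq k+1$ and $p\in\widetilde V$, $\nu(f_i(p))<Q^{i+1}$.
\item For $i\leq k$, $\Omega_i\subset B_C(\Omega_{i+1})$.
\end{enumerate}
\end{lemma}

\begin{proof}
By induction and Lemma \ref{nested}(2), $f_i(p)\notin\Int\Omega_i$ for $i\leq k$. Since $T_{k+1}=\emptyset$, this gives (2). With Fact \ref{contract} it also gives all of (1) except $\rho_i\leq\rho_{i+1}+C$. That inequality follows from (3), which bounds $d(f_i(p),f_{i+1}(p))$.

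For (3), let $h$ be the least integer with $2^h\geq2Q$. Suppose $x\in T_i$ is at distance at least $ht_0$ from the axis, and let $x'$ be obtained by moving $x$ that far toward it. Let $A=\{j\mid d(x,g^jx)\leq\epsilon\}$. Applying Fact \ref{contract} to $h$ successive metric neighborhoods of the axis shows that $d(x',g^jx')\leq2^{-h}\epsilon$ for $j\in A$. At least $2^h(|A|-1)+1\geq Q|A|$ integers are sums of $2^h$ elements of $A$, so $x'\in T_{i+1}$. Thus each point of $T_i$ is within $ht_0$ of either $T_{i+1}$ or the axis, and (3) follows.
\end{proof}

The next lemma is the only place where dimension three must be excluded. The principle that short geodesics force large tubes in higher dimensions goes back to Gromov \cite{Gro}.

\begin{lemma}\label{count}
For $i\leq k+1$, a subset of $V$ that is $1$-separated for $\bar\rho_i$ has at most $C2^{-i}m$ points.
\end{lemma}

\begin{proof}
Each ray normal to the axis meets $\partial\Omega_0$ exactly once, so $\partial\Omega_0$ is connected. It and $\widetilde V$ lie within $\delta$ of each other. Joining points of $V$ at $\bar\rho_0$-distance at most $1$ therefore gives a connected graph, and some walk of fewer than $2m$ steps visits all its vertices. For $i\leq k$ each step has $\bar\rho_i$-length at most $2^{-i}$, so a $1$-separated set has at most $1+2^{1-i}m$ points. For $i=k+1$ it has at most one, since $\ell<1$. It remains to show that $2^k\leq Cm$.

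The holonomy of the core geodesic is an orthogonal map of a normal space of dimension $n-1\geq3$, so it has a proper non-zero invariant subspace. This extends to a parallel, $P$-invariant subbundle $\mathcal E$ of the normal bundle of the axis. For $x$ off the axis let $\xi(x)$ be the unit normal vector that points to $x$, and let $\theta(x)$ be the length of the projection of $\xi(x)$ to $\mathcal E$. The function $\theta$ is $P$-invariant and constant on normal rays, and it takes both values $0$ and $1$ on $\partial\Omega_0$.

We claim that $\theta$ has a bounded local Lipschitz constant at distances $t\in[1/2,1]$ from the axis. A variation of normal rays gives a Jacobi field $J$ with $J(0)$ tangent to the axis and $J'(0)$, the covariant derivative of $\xi$, normal to it. Since $|J|$ is convex and $J(0)\perp J'(0)$, we have $|J(0)|\leq|J(t)|$. Write $J=J_1+J_2$ with $J_1'(0)=0$ and $J_2(0)=0$. The curvature bounds give $|J_1(t)|\leq|J(0)|\cosh t$ and $|J_2(t)|\geq t|J'(0)|$. Hence $t|J'(0)|\leq(1+\cosh t)|J(t)|$, which proves the claim.

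By Lemma \ref{nested}(2), points outside $\Int\Omega_0$ are at distance at least $1+kt_0$ from the axis. If two such points are within $1$ of each other then, by $k$ applications of Fact \ref{contract}, their projections to the $1$-neighborhood of the axis are within $2^{-k}$. So their $\theta$-values differ by at most $C2^{-k}$. Following the walk gives $1\leq C2^{-k}(2m+2)$.
\end{proof}

Let $V_0=V$. For $i\leq k$ choose a maximal subset $V_{i+1}\subset V_i$ that is $1$-separated for $\bar\rho_{i+1}$, and a retraction $\phi\colon V_i\to V_{i+1}$ with $\bar\rho_{i+1}(v,\phi(v))<1$. Let $\phi_i\colon V\to V_i$ be the composite, and let $L_i$ be the complex whose simplices are the $\phi_i$-images of those of $L$. We obtain simplicial maps
$$L=L_0\to L_1\to\cdots\to L_{k+1},$$
where $L_{k+1}$ is a single vertex $\omega$. We regard simplices of different $L_i$ as distinct. For a simplex $\sigma$ of $L_i$ let $U_\sigma=\phi_i^{-1}(\sigma)\subset V$.

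\begin{proposition}\label{hierarchy}
Each $L_i$ is a $(C,C2^{-i}m)$-complex, and the maps $\phi$ have fibers of bounded cardinality. For a simplex $\sigma$ of $L_i$, the $\bar\rho_i$-diameter of $U_\sigma$ is at most $9$.
\end{proposition}

\begin{proof}
We have $\bar\rho_i(v,\phi_i(v))\leq2$ for all $v\in V$. This follows by induction from Lemma \ref{metrics}(1) for $i\leq k$, and is clear for $i=k+1$. Simplices of $L$ have $\bar\rho_i$-diameter at most $1$, so the diameter of $U_\sigma$ is at most $4+1+4$. The fibers of $\phi$ in $V_i$ have bounded $\bar\rho_i$-diameter, again by Lemma \ref{metrics}(1). Since $V_i$ is $\delta/2$-separated for $\bar\rho_i$, Fact \ref{packing} bounds their cardinality and the degree of $L_i$. Lemma \ref{count} bounds $|V_i|$ for $i\geq1$.
\end{proof}

\section{Small classifying spaces for abelian groups}\label{abelian}

For a finite set $A\subset\Z$ containing $0$, consider the abelian group with generators $[j]$, $j\in A$, and a relation $[j]+[j']=[j+j']$ whenever $j$, $j'$ and $j+j'$ all lie in $A$. Let $\Lambda(A)$ be its quotient by its torsion subgroup. An inclusion $A\subset A'$ induces a homomorphism $\Lambda(A)\to\Lambda(A')$. This is a variant of the universal ambient group of additive combinatorics, and the next proof uses standard devices from that subject \cite{TV}.

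\begin{lemma}\label{rank}
Suppose $A$ has subsets $A_0$ and $F$ with $0\in A_0$, $|F|\leq\kappa$, and
$$A_0+A_0\subset A\subset A_0+F.$$
Then $\Lambda(A)$ has rank at most $\kappa$. It has a basis in which the coordinates of each $[j]$ have absolute value at most $2^{C(1+\log|A|)^2}$, where $C$ depends only on $\kappa$.
\end{lemma}

\begin{proof}
Write $[A]$ for the set of generators and $h[A]$ for its $h$-fold sumset. We have $[A_0]+[A_0]\subset[A]\subset[A_0]+[F]$, so by induction $h[A]\subset[A_0]+(2h-1)[F]$. Hence
\begin{equation}\label{growth}
|h[A]|\leq|A|(2h)^\kappa.
\end{equation}
If $r$ is the rank then $|h[A]|\geq\binom{h+r}{r}$ for all $h$, so $r\leq\kappa$. We may assume $r>0$.

Let $b_1,\dots,b_h$ be a maximal subset of $[A]$ whose $2^h$ subset sums are distinct. By (\ref{growth}), $h\leq C(1+\log|A|)$. By maximality each generator can be written as $[j]=\sum_l\eta_l(j)b_l$ with $\eta(j)\in\{0,\pm1\}^h$. If $[j]=b_l$ we take $\eta(j)$ to be the $l$th unit vector. Evaluation on the $b_l$ then identifies $\operatorname{Hom}(\Lambda(A),\Z)$ with the lattice of $w\in\Z^h$ that satisfy
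$$w\cdot\bigl(\eta(j)+\eta(j')-\eta(j+j')\bigr)=0$$
for each defining relation. These equations have coefficients of absolute value at most $3$. By Cramer's rule they have $r$ independent integer solutions of sup norm at most $3^hh!$. The lattice has a basis whose members are combinations of these solutions with coefficients in $[0,1]$. In the dual basis, the coordinates of $[j]$ are at most $rh3^hh!$ in absolute value.
\end{proof}

\begin{definition}\label{size}
Let $U$ be a finite set and $\Lambda$ a free abelian group with a chosen finite basis. A \emph{complex on $U\times\Lambda$} is a non-empty simplicial complex with vertices in $U\times\Lambda$ that is invariant under translation by $\Lambda$. It has \emph{size at most $s$}, for an integer $s\geq1$, if it has at most $s$ orbits of simplices and the $\Lambda$-components of adjacent vertices differ by at most $2^s$ in the sup norm.
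\end{definition}

Note that size depends only logarithmically on the lengths of edges. The following is the key combinatorial fact.

\begin{proposition}\label{hull}
Suppose $\Lambda$ has rank at most $r$. Every complex on $U\times\Lambda$ of dimension less than $q$ and size at most $s$ is contained in a contractible one of dimension at most $C$ and size at most $Cs^C$, where $C$ depends only on $q$ and $r$.
\end{proposition}

\begin{proof}
First suppose that $U$ is a point and $\Lambda=\Z$. Let $\mathcal F$ be a set of representatives for the orbits of simplices. Let $E$ consist of all translates of the non-empty sets $\tau$ such that
$$\tau\subset F+2^j\Z\quad\text{and}\quad\operatorname{diam}\tau\leq2^{j+1},\qquad\text{for some }F\in\mathcal F\text{ and }0\leq j\leq s.$$
Then $E$ contains the given complex, its simplices have at most $3q$ vertices, and they fall into at most $q2^{3q}s(s+1)$ orbits.

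Let $E(D)$ be the subcomplex of simplices with diameter at most $D$. Then $E(1)$ is a line. For $D\geq2$ choose $h$ with $2^h<D\leq2^{h+1}$. If $\tau$ as above has diameter $D$ then $h\leq j$, so $\tau\cup\{\min\tau+2^h\}$ lies in $F+2^h\Z$ and is a simplex of $E(D)$. Thus the link in $E(D)$ of each edge $\{x,x+D\}$ of $E$ is a cone with apex $x+2^h$. The open stars of these edges are disjoint, and their complement is $E(D-1)$. So $E(D)$ deformation retracts to $E(D-1)$, and $E$ is contractible.

In general we may assume that $\Lambda=\Z^r$. Project the given complex to each factor of $U\times\Z\times\cdots\times\Z$. Enlarge the image in $U$ to a cone $E^0$ by joining all its simplices to one of its vertices. Enlarge the other images to contractible complexes $E^1,\dots,E^r$ as above. Let $E$ consist of the non-empty subsets of products $\tau_0\times\cdots\times\tau_r$, where $\tau_l$ is a simplex of $E^l$. This contains the given complex and satisfies the required bounds. Its cover by the simplices spanned by such products has the same nerve as the cover of $|E^0|\times\cdots\times|E^r|$ by closed cells. So $E$ is contractible by the nerve lemma.
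\end{proof}

\section{Reducing the degree}\label{degree}

The complexes of Proposition \ref{hull} have vertices of large degree. Here we remove such vertices at a cost polynomial in their degrees.

The \emph{cylinder} of a simplicial map $\psi\colon K\to K'$ is obtained from the disjoint union of $K$ and $K'$ by adding the simplex $\sigma\cup\psi(\sigma)$, and its faces, for each simplex $\sigma$ of $K$. The map $\psi$ extends to a simplicial retraction of the cylinder to $K'$ that is contiguous to the identity. So $K'$ is a deformation retract of the cylinder. Both $K$ and $K'$ are full subcomplexes.

The next lemma is a crude combinatorial relative of the thick embeddings of \cite{GG}.

\begin{lemma}\label{cone}
For each $\Delta$ there exists $C$ such that every $(\Delta,s)$-complex $K$, $s\geq1$, is a full subcomplex of a contractible $(C,Cs^C)$-complex.
\end{lemma}

\begin{proof}
We may assume the vertices are $1,\dots,s$, with $s\geq2$. Color them with $\Delta+1$ colors so that adjacent vertices have different colors. Give Euclidean spaces their standard triangulations, whose simplices are the coordinatewise increasing chains of integer points that lie in a unit cube. Let
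$$Z=\{x\in[0,s]^s\mid\max\nolimits_vx_v\geq1\text{ and the support of $x$ is a simplex of }K\}.$$
This is a subcomplex, homeomorphic to $K\times[1,s]$. Its end $Z_1=\{\max x_v=1\}$ is the barycentric subdivision of $K$; let $Z_s=\{\max x_v=s\}$ be the other end. If $x$ is a vertex with $x_v>0$ then every simplex containing $x$ is supported on $v$ and its neighbors. So $Z$ is a $(3^{\Delta+1},s(s+1)^{\Delta+1})$-complex.

Define a simplicial map $\psi$ from $Z_s$ to the cube $[0,s]^{2(\Delta+1)}$ by assigning to a vertex $x$, for each color, the pair
$$\Bigl(\sum x_v,\ \sum\min\{x_v,v\}\Bigr),$$
where the sums are over the vertices $v$ of that color. On any simplex at most one $v$ contributes to each sum, so $\psi$ is indeed simplicial. Some pair in $\psi(x)$ has the form $(s,v)$, and it identifies a vertex $v$ in the support of $x$. Since $x$ is determined by its support and $\psi(x)$, each vertex has at most $2^\Delta$ preimages.

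Attach the cylinder of $\psi$ to $Z$ along $Z_s$. The result deformation retracts to the cube. Then attach along $Z_1$ the cylinder of the homotopy equivalence $Z_1\to K$ that takes each barycenter to the largest vertex of its simplex. The union is the required complex.
\end{proof}

\begin{proposition}\label{bounded degree}
For each $q$ there exists $C$ such that every finite simplicial complex $K$ of dimension at most $q$ is homotopy equivalent to a $\bigl(C,\,C\sum_v(1+\deg v)^C\bigr)$-complex, where the sum is over the vertices of $K$.
\end{proposition}

\begin{proof}
We define a contractible complex $D(\sigma)$ for each simplex $\sigma$ of $K$, in order of decreasing dimension. If $\sigma$ is maximal it is a new point. Otherwise it is obtained by applying Lemma \ref{cone} to $\bigcup_{\tau\supsetneq\sigma}D(\tau)$, using new vertices. A simplex that is added in the construction of $D(\tau)$ then belongs to $D(\sigma)$ if and only if $\sigma\subset\tau$.

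In particular each vertex lies in fewer than $2^{q+1}$ of these complexes. There are at most $q+1$ stages, so their degrees, and that of their union, are bounded in terms of $q$. A vertex $v$ of $K$ lies in at most $(1+\deg v)^q$ simplices, so by induction $D(\sigma)$ has at most $C(1+\deg v)^C$ vertices whenever $v\in\sigma$. Finally, $D(v_0)\cap\cdots\cap D(v_l)$ equals $D(\sigma)$ if $\sigma=\{v_0,\dots,v_l\}$ is a simplex of $K$, and is otherwise empty. By the nerve lemma $\bigcup_vD(v)$ is homotopy equivalent to $K$.
\end{proof}

\section{Filling the tubes}\label{filling}

We return to the tube $W$ and the complexes $L_i$ of Section \ref{layers}. For simplices $\sigma$ of $L_i$ and $\tau$ of $L_{i'}$, write $\sigma\preceq\tau$ if $i\leq i'$ and $U_\sigma\subset U_\tau$. This holds if $\sigma$ is a face of $\tau$, if $\tau=\phi(\sigma)$, or if $\tau=\omega$.

\subsection{The local groups}
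For a simplex $\sigma$ of $L_i$ define
$$A_\sigma=\{j\in\Z\mid\rho_i(p,g^jp)\leq36\text{ for some }p\in\widetilde V\text{ lying over }U_\sigma\},\qquad\Lambda_\sigma=\Lambda(A_\sigma).$$
If $\sigma\preceq\tau$ then $A_\sigma\subset A_\tau$ by Lemma \ref{metrics}(1), so there is a natural homomorphism $\Lambda_\sigma\to\Lambda_\tau$.

\begin{lemma}\label{local groups}
The groups $\Lambda_\sigma$ have bounded rank. They have bases such that, whenever $\sigma\preceq\tau$ with $\tau$ in $L_i$, the coordinates of each generator $[j]$ of $\Lambda_\tau$ and the matrix entries of $\Lambda_\sigma\to\Lambda_\tau$ have absolute value at most $2^{C(i+1)^2}$.
\end{lemma}

\begin{proof}
Fix $p$ over $U_\tau$, let $x=f_i(p)$, and let $A_0=\{j\mid d(x,g^jx)\leq18\}$. Then $A_0+A_0\subset A_\tau$. The displacement of $g^j$ is constant on each $P$-orbit, and $U_\tau$ has diameter at most $9$, so $d(x,g^jx)\leq54$ for all $j\in A_\tau$. Covering $B_{54}(x)$ by sets of diameter at most $18$ shows that $A_\tau\subset A_0+F$ for a subset $F\subset A_\tau$ with $|F|\leq\beta(54,18)$. By Lemmas \ref{harnack} and \ref{metrics}(2), $|A_\tau|\leq CQ^{i+1}$. Lemma \ref{rank} now bounds the rank and the coordinates of generators. The homomorphism takes generators to generators, so Cramer's rule, applied to a maximal independent set of generators of $\Lambda_\sigma$, bounds its matrix.
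\end{proof}

For each simplex $\sigma$ of $L_i$ choose lifts $p_\sigma(u)\in\widetilde V$ of the points $u\in U_\sigma$ that are pairwise at $\rho_i$-distance at most $18$. If $i=0$, choose them to span a simplex of $\widetilde L$.

Suppose $\sigma\preceq\tau$, with $\tau$ in $L_i$, and write $p_\sigma(u)=g^{e(u)}p_\tau(u)$ for $u\in U_\sigma$. For $u,v\in U_\sigma$, both $p_\tau(v)$ and $g^{e(v)-e(u)}p_\tau(v)$ are within $\rho_i$-distance $18$ of $p_\tau(u)$. Hence $e(v)-e(u)\in A_\tau$. Fixing $u_0\in U_\sigma$, we may therefore define
$$\Phi_{\sigma\tau}\colon U_\sigma\times\Lambda_\sigma\to U_\tau\times\Lambda_\tau,\qquad(u,x)\mapsto\bigl(u,\ \bar x+[e(u)-e(u_0)]\bigr),$$
where $\bar x$ is the image of $x$ in $\Lambda_\tau$. This map is equivariant for $\Lambda_\sigma\to\Lambda_\tau$.

\begin{lemma}\label{functor}
Up to translations of the target, $\Phi_{\sigma\tau}$ is independent of $u_0$, and $\Phi_{\tau\upsilon}\Phi_{\sigma\tau}=\Phi_{\sigma\upsilon}$ whenever $\sigma\preceq\tau\preceq\upsilon$.
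\end{lemma}

\begin{proof}
The identity $[e(u)-e(u_0)]=[e(u)-e(u_1)]+[e(u_1)-e(u_0)]$ is a defining relation of $\Lambda_\tau$, which proves the first assertion. For the second, use the same $u_0$ for all three maps. Their exponent functions satisfy $e_{\sigma\upsilon}=e_{\sigma\tau}+e_{\tau\upsilon}$ on $U_\sigma$. For each of them the difference of the values at $u$ and $u_0$ lies in $A_\upsilon$, so the required identity is a defining relation of $\Lambda_\upsilon$.
\end{proof}

At the last layer, $A_\omega=\{j\mid|j|\ell\leq36\}$ is an interval containing $\pm1$. So $[j]\mapsto j$ identifies $\Lambda_\omega$ with $\Z\cong P$, and $(u,j)\mapsto g^jp_\omega(u)$ identifies $U_\omega\times\Lambda_\omega$ with $\widetilde V$. For a simplex $\sigma$ of $L_0$, the map $\Phi_{\sigma\omega}$ takes $\sigma\times\{0\}$ to a lift of $\sigma$ in $\widetilde L$.

\subsection{Assembling the filling}
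We omit subscripts on $\Phi$ when they are clear from context.

\begin{lemma}\label{models}
For each simplex $\sigma$ of each $L_i$ there are contractible complexes $E_\sigma\subset E_\sigma^+$ on $U_\sigma\times\Lambda_\sigma$, of bounded dimension and size at most $C(i+1)^C$, such that:
\begin{enumerate}
\item if $\sigma$ is a face of $\tau$ then $\Phi(E_\sigma)\subset E_\tau$ and $\Phi(E_\sigma^+)\subset E_\tau^+$;
\item if $i\leq k$ then $\Phi(E_\sigma)\subset E^+_{\phi(\sigma)}$; and
\item if $i=0$ then $\sigma\times\{0\}$ is a simplex of $E_\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{local groups}, if $\tau$ is in $L_i$ then the $\Lambda_\tau$-translates of the image under $\Phi_{\sigma\tau}$ of a complex of size at most $s$ form a complex of size at most $s+C(i+1)^2$.

First construct the $E_\tau$, for each $L_i$ separately, in order of increasing dimension. Take the images of the $E_\sigma$ for the proper faces $\sigma$ of $\tau$, together with one vertex and, if $i=0$, the simplex $\tau\times\{0\}$. Apply Proposition \ref{hull} to the complex generated by their translates. There are boundedly many stages, and boundedly many complexes enter at each, so the required bounds hold.

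Then construct the $E_\tau^+$ in the same way. This time start from $E_\tau$, the images of the $E_\sigma^+$ for the proper faces $\sigma$ of $\tau$, and the images of the $E_\sigma$ with $\phi(\sigma)=\tau$. By Proposition \ref{hierarchy} there are again boundedly many of these.
\end{proof}

The use of two families keeps the dimensions and sizes from compounding from layer to layer: $E_\tau^+$ receives the previous layer, but only $E_\tau$ is passed on to the next.

\begin{proposition}\label{fill}
The tube $W$ has a filling $K_W$ of bounded dimension, containing the second barycentric subdivision of $L$, such that for every $p\geq0$,
$$\sum_{v\in K_W}(1+\deg v)^p\leq C_p\,m.$$
Here $C_p$ depends only on $p$, $n$ and $a$.
\end{proposition}

\begin{proof}
For a complex $E$ on $U\times\Lambda$ let $\calp(E)$ be the set of $\Lambda$-orbits of non-empty chains of simplices of $E$, ordered by inclusion of representatives. We identify each poset with its order complex. Since $\Lambda$ acts freely on simplices, and different subchains of a chain lie in different orbits, $\calp(E)$ is the second barycentric subdivision of $E/\Lambda$. It is a $K(\Lambda,1)$ if $E$ is contractible. By Lemma \ref{functor} the maps $\Phi$ induce well-defined order-preserving maps of these posets, which respect composition exactly.

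Let $Y_i$ be the poset of pairs $(\sigma,c)$, where $\sigma$ is a simplex of $L_i$ and $c\in\calp(E_\sigma)$, ordered by
$$(\sigma,c)\leq(\tau,c')\iff\sigma\subset\tau\ \text{ and }\ \Phi(c)\leq c'.$$
Define $Y_i^+\supset Y_i$ in the same way from the $E_\sigma^+$. By Thomason's theorem \cite{Tho}, these are the homotopy colimits of the diagrams $\calp(E_\sigma)$ and $\calp(E_\sigma^+)$ over the face poset of $L_i$. Each inclusion $\calp(E_\sigma)\to\calp(E_\sigma^+)$ is a homotopy equivalence, so the inclusion $Y_i\to Y_i^+$ is one too.

By Lemma \ref{models}(2), $(\sigma,c)\mapsto(\phi(\sigma),\Phi(c))$ is an order-preserving map $Y_i\to Y_{i+1}^+$. Regard the second barycentric subdivision $L''$ of $L$ as the poset of chains of simplices. By Lemma \ref{models}(3) we may send a chain $c$ with largest member $\sigma$ to $(\sigma,c\times\{0\})$. This defines a map $L''\to Y_0^+$, which preserves order because the exponent function $e$ is constant for each inclusion of simplices of $L_0$. Let $K_W$ be the union of the cylinders of the arrows in
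$$L''\to Y_0^+\supset Y_0\to Y_1^+\supset Y_1\to\cdots\supset Y_k\to Y_{k+1}^+.$$

By induction, the union of the cylinders as far as $Y_i^+$ deformation retracts to $Y_i^+$, and hence to $Y_i$. So $K_W$ deformation retracts to $Y_{k+1}^+=\calp(E_\omega^+)$. Let $E_\infty$ be the complex of all finite subsets of $\widetilde V=U_\omega\times\Lambda_\omega$, so that $\calp(E_\infty)$ is a $K(P,1)$. The maps $Y_i^+\to\calp(E_\infty)$ given by $(\sigma,c)\mapsto\Phi_{\sigma\omega}(c)$ commute with the arrows above, so they extend over $K_W$. The extension is a homotopy equivalence, since its restriction to $\calp(E_\omega^+)$ is one. On $L''$ it is the map induced by the inclusion $\widetilde L\subset E_\infty$. Thus $K_W$ is a filling.

Its dimension is bounded because those of the $L_i$ and $E_\sigma^+$ are. At most $C(i+1)^C$ vertices of $Y_i^+$ lie over each simplex of $L_i$. By Proposition \ref{hierarchy}, the neighbors in $K_W$ of such a vertex lie over a bounded number of simplices of $L_{i-1}$, $L_i$ and $L_{i+1}$, apart from boundedly many in $L''$ if $i=0$. So its degree is at most $C(i+1)^C$. The vertices of $L''$ number at most $Cm$ and have bounded degree. Since $L_i$ has at most $C2^{-i}m$ simplices, the sum in question is at most
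$$C^{p+1}m\sum_{i\geq0}2^{-i}(i+1)^{C(p+1)}.\qedhere$$
\end{proof}

\begin{theorem}\label{main}\MainText\end{theorem}

\begin{proof}
Attach the fillings of Proposition \ref{fill} to the second barycentric subdivision of $N$. By Proposition \ref{pushout} the resulting complex $K$ is homotopy equivalent to $M$. It has bounded dimension. Since $N$ has bounded degree and the $L_W$ are disjoint, for each $p$ the sum of $(1+\deg v)^p$ over the vertices of $K$ is at most a constant, depending on $p$, $n$ and $a$, times $|\cals|\leq C\vol M$. Proposition \ref{bounded degree} completes the proof.
\end{proof}

\begin{remark}
For closed $M$ the bound is optimal up to the value of the constant. A homotopy equivalence $K\to M$ can be straightened on each simplex. The $n$-skeleton then maps onto $M$, since it carries the mod $2$ fundamental class, and straight $n$-simplices have bounded volume \cite{IY,Th}. So $K$ has at least $(\vol M)/C$ simplices.
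\end{remark}

\begin{corollary}\label{gelander}\GelText\end{corollary}

\begin{proof}
For arithmetic $\Gamma$ this is proved in \cite{Gel} when $M$ is non-compact, and in \cite{FHR} in general. If $\Gamma$ is not arithmetic then $X$ has rank one by Margulis' arithmeticity theorem \cite{Mar}. If $\dim X\geq4$, rescale so that the curvatures lie in $[-1,-1/4]$ and apply Theorem \ref{main}. If $\dim X=2$ then, with curvature $-1$, $M$ is homotopy equivalent to a surface glued from $(\vol M)/2\pi$ copies of a fixed triangulated pair of pants.
\end{proof}

\section{Triangulating manifolds of even dimension}\label{triangulating}

Now let $X=\mathbb H^n$ with $n$ even. We use the hyperboloid model in $\mathbb R^{n+1}$. A generator $g$ of an axial subgroup $P$ preserves the plane spanned by its axis, and acts orthogonally on the Lorentz-orthogonal complement. This has odd dimension $n-1$, so it contains a unit vector $\mathbf e$ with $g\mathbf e=\pm\mathbf e$. The reflection $\iota$ in the \emph{mirror} $\mathbf e^\perp\cap\mathbb H^n$ commutes with $g$. It therefore preserves $\nu_P$, and hence $H_0(P)$. We will fill the tube with prisms perpendicular to the mirror.

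All choices below are made for one subgroup in each conjugacy class and extended by the action of $\Gamma$.

\begin{lemma}\label{polyhedron}
For each deep $P$ there is a $P$-invariant family of closed half-spaces whose intersection $R(P)$ satisfies:
\begin{enumerate}
\item $\Omega_0(P)\subset R(P)\subset B_3(H_0(P))$;
\item each unit ball centered in $B_4(H_0(P))$ meets boundedly many of the bounding hyperplanes; and
\item if $P$ is axial then $\iota$ preserves the family, but preserves none of the bounding hyperplanes.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $H=H_0(P)$ and $\Sigma=\partial B_3(H)$. Choose a $P$-invariant set $Z\subset\Sigma$ that comes within $1$ of every point of $\Sigma$ and has boundedly many points in each unit ball. By Lemma \ref{nested}(3), the preimage of a maximal $1/2$-separated subset of $\Sigma/P$ will do. If $P$ is axial then the mirror passes through the interior of the convex set $B_3(H)$, so it meets $\Sigma$ in a nowhere dense set. In this case perturb $Z$ off the mirror and then add its $\iota$-image.

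For $z\in Z$ let $z''$ be the nearest point of $H$, and let $z'$ be the point of the segment $[z'',z]$ at distance $1$ from $z''$. Let $\Pi_z$ be the hyperplane through $z'$ perpendicular to the segment. It supports $\Omega_0(P)$, and we take the half-space that contains $\Omega_0(P)$. This is at distance $2$ from $z$, so $R(P)$ misses $\Sigma$. Since $R(P)$ is connected, (1) follows.

The parallel construction at $z''$ gives a support hyperplane for $H$. Measuring distance to it shows that
\begin{equation}\label{diverge}
\sinh d(x,H)\geq\sinh1\,\cosh d(x,z')\qquad\text{for }x\in\Pi_z.
\end{equation}
So $\Pi_z\cap B_5(H)$ lies within a bounded distance of $z$, which gives (2). Also by (\ref{diverge}), $z'$ is the unique point of $\Pi_z$ nearest to $H$. If $\iota$ preserved $\Pi_z$ it would thus fix $z'$ and $z''$, and hence $z$. This proves (3).
\end{proof}

We use the following form of the main theorem of \cite{DeB}. Let $\widetilde\cals\subset\mathbb H^n$ be non-empty, locally finite, and invariant under a torsion-free lattice in $\mathit{SO}^+(1,n)$. Consider the balls and horoballs $B$ that meet $\widetilde\cals$ but have no point of it in their interiors. Then the closed convex hulls of the sets $B\cap\widetilde\cals$ form a locally finite polyhedral complex with union $\mathbb H^n$, the \emph{Delaunay tessellation}. Being canonical, it is preserved by every isometry that preserves $\widetilde\cals$, so we need not assume that $M$ is orientable.

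\begin{theorem}\label{even}\EvenText\end{theorem}

\begin{proof}
Let $X_1$ consist of the points at distance at least $1/2$ from $H_0(P)$ for every deep $P$, and let $X_2\subset X_1$ be the complement of the interiors of the $R(P)$. Let $\widetilde\cals$ be the preimage of a maximal $\delta$-separated subset of $X_1/\Gamma$. By Lemma \ref{nested}(3) it is $\delta$-separated and has at most $C\vol M$ orbits.

Suppose a Delaunay cell of $\widetilde\cals$ contains a point $x\in X_2$. If its ball $B$ were a horoball, or had radius greater than $\delta$, then $B$ would contain a ball of radius $\delta$ that contains $x$. The center of this ball would lie in $X_1$ at distance at least $\delta$ from $\widetilde\cals$, contradicting maximality. So the cell has diameter at most $2\delta$.

Call a $\Gamma$-invariant polyhedral complex \emph{uniform} if its cells have diameter at most $2\delta$ and lie within $2\delta$ of $\widetilde\cals$, and each unit ball meets boundedly many of them. A uniform complex has at most $C\vol M$ orbits of cells. The Delaunay cells that meet $X_2$, with their faces, form a uniform complex. A uniform subdivision of an invariant subcomplex extends to a uniform subdivision of the whole: in order of increasing dimension, replace each remaining cell by the cone on its subdivided boundary from an equivariantly chosen interior point.

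We make two such subdivisions. First, for each deep $P$, cut the cells that meet $R(P)$, and their faces, by all the bounding hyperplanes of $R(P)$. This preserves uniformity by Lemma \ref{polyhedron}(2), and the cells involved for different $P$ are disjoint by Lemma \ref{nested}(1). Now $X_2$ is a subcomplex, and we discard the cells not contained in it. Second, for each deep axial $P$, replace the cell structure of $\partial R(P)$ by its common refinement with its $\iota$-image, and cut this by the mirror. We obtain a uniform decomposition of $X_2$ that is $\iota$-invariant on each such boundary.

Fix a deep axial $P$ and let $R=R(P)$. A geodesic perpendicular to the mirror spans a plane containing $\mathbf e$. Any hyperplane containing such a geodesic is $\iota$-invariant, so by Lemma \ref{polyhedron}(3) it is not a bounding hyperplane of $R$. Moreover $R$ lies within a finite distance of the axis, since $\nu_P\geq2$ on it. It follows that if such a geodesic meets $R$ then it does so in a compact, possibly degenerate segment $[x,\iota x]$, and meets $\partial R$ only in $x$ and $\iota x$.

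For a cell $F$ of $\partial R$ let
$$F^*=\bigcup_{x\in F}[x,\iota x].$$
Since $F$ lies on one side of the mirror, $F^*$ is the convex hull of $F\cup\iota F$. Its faces are those of $F$ and $\iota F$, together with the sets $F_0^*$ for faces $F_0$ of $F$. By the previous paragraph the $F^*$ cover $R$, and $F_1^*\cap F_2^*=(F_1\cap F_2)^*$ for cells $F_1$ and $F_2$ on the same side. So these prisms extend the cell structure of $\partial R$ over $R$. The extension is $P$-invariant because $g$ commutes with $\iota$.

We have added no vertices, and at most one cell for each cell of $\partial R$. After doing this for every deep axial $P$ there are still at most $C\vol M$ orbits of cells, each cell is compact with boundedly many faces, and each vertex lies in boundedly many cells. Since $\Gamma$ is torsion-free it permutes the cells freely. An equivariant second barycentric subdivision therefore descends to a geodesic triangulation with the required bounds. Its underlying space is the complement in $M$ of the sets $\Int R(P)/P$ for parabolic $P$, which are cusp neighborhoods by Lemma \ref{cusp}.
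\end{proof}

\begin{remark}
The parity of $n$ was used only to find $\mathbf e$. So Theorem \ref{even} also holds in odd dimensions for manifolds in which the normal holonomy of every closed geodesic of length at most $\epsilon$ has a real eigenvalue.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BaGS} U.~Bader, T.~Gelander and R.~Sauer, Homology and homotopy complexity in negative curvature, \emph{J. Eur. Math. Soc.} 22 (2020), 2537--2571.

\bibitem{BGS} W.~Ballmann, M.~Gromov and V.~Schroeder, \emph{Manifolds of nonpositive curvature}, Progress in Mathematics 61, Birkh\"auser, 1985.

\bibitem{BT} M.~Belolipetsky and S.~Thomson, Systoles of hyperbolic manifolds, \emph{Algebr. Geom. Topol.} 11 (2011), 1455--1469.

\bibitem{Bow} B.~H. Bowditch, Geometrical finiteness with variable negative curvature, \emph{Duke Math. J.} 77 (1995), 229--274.

\bibitem{DeB} J.~DeBlois, The Delaunay tessellation in hyperbolic space, \emph{Math. Proc. Cambridge Philos. Soc.} 164 (2018), 15--46.

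\bibitem{Fr} M.~Fr\k{a}czyk, Strong limit multiplicity for arithmetic hyperbolic surfaces and $3$-manifolds, \emph{Invent. Math.} 224 (2021), 917--985.

\bibitem{FHR} M.~Fr\k{a}czyk, S.~Hurtado and J.~Raimbault, Topological complexity of arithmetic locally symmetric spaces, arXiv preprint, 2022.

\bibitem{Gel} T.~Gelander, Homotopy type and volume of locally symmetric manifolds, \emph{Duke Math. J.} 124 (2004), 459--515.

\bibitem{Gro} M.~Gromov, Manifolds of negative curvature, \emph{J. Differential Geom.} 13 (1978), 223--230.

\bibitem{GG} M.~Gromov and L.~Guth, Generalizations of the Kolmogorov--Barzdin embedding estimates, \emph{Duke Math. J.} 161 (2012), 2549--2603.

\bibitem{IY} H.~Inoue and K.~Yano, The Gromov invariant of negatively curved manifolds, \emph{Topology} 21 (1982), 83--89.

\bibitem{Mar} G.~A. Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

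\bibitem{TV} T.~Tao and V.~Vu, \emph{Additive combinatorics}, Cambridge University Press, 2006.

\bibitem{Tho} R.~W. Thomason, Homotopy colimits in the category of small categories, \emph{Math. Proc. Cambridge Philos. Soc.} 85 (1979), 91--109.

\bibitem{Th} W.~P. Thurston, \emph{The geometry and topology of three-manifolds}, Princeton lecture notes, 1979.

\end{thebibliography}

\end{document}
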